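\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[totalwidth=14cm,totalheight=21cm,hmarginratio=1:1]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Hit}{\mathrm{Hit}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Ree}{\operatorname{Re}}
\newcommand{\Imm}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}
\newcommand{\eps}{\varepsilon}

\title[Arbitrarily many minimal surfaces]{Hitchin representations with arbitrarily many minimal surfaces}
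\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, in sufficiently large fixed genus and rank, there is no bound on the number of equivariant minimal surfaces of a Hitchin representation, nor on the Teichm\"uller distance between them. Along the way, we approximate sums of extremal length functions by rescaled energy functions of Hitchin representations.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Minimal surfaces are one of the main ways to attach geometry on a closed surface $S$ to a point of the Hitchin component $\Hit_n(S)$ (\cite{Hit}). Labourie (\cite{Lab08}) proved that every Hitchin representation has an equivariant minimal surface in the symmetric space $\SL(n,\R)/\SO(n)$, and conjectured that it is unique. This is true for $n=3$ (\cite{Lab07}, \cite{Lof}), where the induced metric is also uniformly comparable to the Hilbert metric (\cite{BH}, \cite[Section 4.1]{OT}). Ouyang and Tamburelli (\cite{OT}) compactified $\Hit_3(S)$ by studying the limits of these metrics and of the closely related Blaschke metrics. Uniqueness fails for $n\geq4$ and genus at least $3$, by a theorem of Sagman and Smillie (\cite{SS}) that follows work of Markovi\'c (\cite{Mar}).

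For questions about degenerations, a much weaker statement than uniqueness would be enough. One could hope that the minimal surfaces of a representation are bounded in number, or at least lie a bounded distance apart, so that they still assign a coarsely well-defined Riemann surface to each representation. In this paper we prove that both hopes are false.

\begin{bigthm}\label{thmA}
There is an integer $g_0$ such that, for every closed oriented surface $S$ of genus $g\geq g_0$, there is an integer $n_0$ with the following property. For every $n\geq n_0$ and every $N$, there is a non-empty open subset of $\Hit_n(S)$ in which each representation has $N$ equivariant minimal surfaces whose marked conformal structures are pairwise at Teichm\"uller distance at least $N$.
\end{bigthm}

\noindent The genus and the rank are fixed before $N$ is chosen. The construction also shows that the induced metric on a minimal surface need not reflect the degeneration of the representation.

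\begin{bigthm}\label{thmB}
For $S$ and $n$ as above, there are a simple closed curve $\beta$, a constant $c>0$ and, for all large $m$, representations $\rho_m\in\Hit_n(S)$ with equivariant minimal surfaces $\Sigma_m$, such that $\rho_m(\beta)$ stays in one conjugacy class while every essential loop on $\Sigma_m/\pi_1(S)$ has induced length at least $cm$.
\end{bigthm}

Minimal surfaces are the critical points of the energy $E_\rho$, a function on Teichm\"uller space $\T(S)$. We first work with a model for $E_\rho$, a sum of extremal lengths $\Phi=\sum_i\Ext(\mu_i)$. We find foliations $\mu_i$, all disjoint from one curve $\beta$, for which $\Phi$ has a non-degenerate critical point. One might expect that pinching $\beta$ always decreases such a function, but a short argument with Runge's theorem shows otherwise. As $\Phi$ is invariant under the Dehn twist $\tau$ about $\beta$, it then has infinitely many critical points. The following result transfers any finite number of them to Hitchin representations.

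\begin{bigthm}\label{thmC}
Let $\beta$ be a non-separating simple closed curve, and let $\mu_1,\dots,\mu_k$ be measured foliations with $i(\mu_i,\beta)=0$. Let $\mathcal K\subset\T(S)$ be compact and let $\delta>0$. For every sufficiently large $n$ there is a path $(\rho_m)_{m\geq0}$ in $\Hit_n(S)$, with $\rho_m(\beta)$ in a fixed conjugacy class, such that for every $j\in\Z$
\[
\limsup_{m\to\infty}\ \sup_{X\in\tau^j\mathcal K}\Big|\frac{E_{\rho_m}(X)}{m^2}-\sum_{i=1}^k\Ext_X(\mu_i)\Big|\leq\delta .
\]
\end{bigthm}

\noindent The idea is to let $\mu_i$ stretch $2L^i$ directions of $\R^n$, at a rate proportional to $L^{-i/2}$, where $L$ is large. Stretches of such different ranks are almost orthogonal in any relative position. The symmetric space then behaves like the product of the trees dual to the $\mu_i$.

The closest earlier works are \cite{Mar}, \cite{MSS} and \cite{SS}. They construct unstable minimal surfaces by passing to high energy limits. We take from them the use of products of trees as a model, and the comparison between trees and harmonic $1$-forms behind Lemma \ref{lm:hodge}. More recently, Deb, Dhochak, Kumar and Prasad (\cite{DDKP}) showed that $E_\rho$ is Morse for generic $\rho$ and that unstable critical points persist in families. To our knowledge, no earlier result gives an unbounded number of minimal surfaces, or an unbounded distance between them, in fixed genus and rank. Section \ref{sec:questions} describes what our method leaves open.

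\section{Extremal length}\label{sec:ext}

Let $\Gamma=\pi_1(S)$. Given $X\in\T(S)$ and a measured foliation $\mu$, let $q$ be the holomorphic quadratic differential with vertical foliation $\mu$ (\cite{HM}). The extremal length of $\mu$ is $\Ext_X(\mu)=\int_X|q|$. If $\mu=\sum h_\gamma\gamma$ is a weighted multicurve, the vertical leaves of $q$ fill flat cylinders with core curves $\gamma$ and widths $h_\gamma$. We use three classical facts.
\begin{enumerate}[(E1)]
\item $\Ext_X(\mu)$ is continuous in $(X,\mu)$. It changes by a factor of at most $K$ under a $K$-quasiconformal deformation of $X$ (\cite{Ker}).
\item $\Ext_X(\mu)=\sup_\nu i(\mu,\nu)^2/\Ext_X(\nu)$, where $\nu$ ranges over weighted multicurves (\cite{GM}).
\item $\Ext_X(\mu)$ is the least energy $\int_X|df|^2$ of an equivariant map from $\widetilde X$ to the tree dual to $\mu$. The minimum is attained by the projection along the leaves of $q$ (\cite{Wol}).
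\end{enumerate}

For $a\in H^1(S,\R)$, the Hodge norm $\|a\|_X$ is the $L^2$ norm of the harmonic representative. It is smooth in $X$. When working near a point $X_0$, we use a coordinate $x$ on $\T(S)$ centered at $X_0$, and represent nearby points by a smooth family of conformal structures on $S$.

\begin{lemma}\label{lm:hodge}
Let $\omega\neq0$ be a holomorphic $1$-form on $X_0$. Let $a=[\Ree\omega]$, and let $\mu$ be the measured foliation defined by $\Ree\omega$. Then
\[
0\leq\Ext_x(\mu)-\|a\|_x^2=o(|x|^2).
\]
\end{lemma}

\begin{proof}
A primitive of $\alpha=\Ree\omega$ factors through a $1$-Lipschitz function on the dual tree. So the first inequality follows from (E3).

Let $\alpha+du_x$ be the harmonic representative at $x$, normalized so that $\|u_x\|_{C^1}=O(|x|)$. Fix $\theta>0$. Points have zero capacity, so there is a smooth function $\chi$ that vanishes near the zeros of $\alpha$ and satisfies $\int_S(|d\chi|^2+(1-\chi)^2)<\theta$. For small $x$ and $t\in[0,1]$, the form $\alpha_t=\alpha+t\,d(\chi u_x)$ has no zeros on the support of $\chi$. Choose vector fields $v_t$ supported there with $\alpha_t(v_t)=-\chi u_x$. Their flow pulls $\alpha_1$ back to $\alpha$, so $\alpha_1$ also defines $\mu$. By (E3) and the orthogonality of harmonic and exact forms,
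\[
\Ext_x(\mu)\leq\int_S|\alpha_1|_x^2=\|a\|_x^2+\int_S|d((1-\chi)u_x)|_x^2\leq\|a\|^2_x+C\theta|x|^2,
\]
where $C$ does not depend on $\theta$.
\end{proof}

\section{Foliations induced by abelian differentials}\label{sec:necks}

\subsection{Generalities on necks}
We say that a holomorphic $1$-form $\omega$ \emph{has a neck} at a simple closed curve $\beta$ if $\Ree\omega$ has a closed non-singular leaf homotopic to $\beta$. The foliation defined by $\Ree\omega$ then has zero intersection with $\beta$.

Necks are stable in the following sense. Suppose that $\omega'$ is uniformly close to $\omega$ on an annular neighborhood of the closed leaf, and that $\Ree\int_\beta\omega'=0$. Then $\omega'$ has a neck at $\beta$, because a compact regular level curve of a function persists under $C^1$ perturbation.

We begin on $\C^*$, with $\beta$ the unit circle. There $dz/z$ has a neck.

\begin{lemma}\label{lm:laurent}
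There are Laurent polynomials $R_1,\dots,R_J$ with real constant terms, and a number $t>0$, such that each $R_j\,dz/z$ has a neck at the unit circle and
\[
R_1^2+\dots+R_J^2+t=0.
\]
\end{lemma}

\begin{proof}
Let $\sigma$ be a real-analytic regular simple closed curve $z(\theta)=e^{r(\theta)+i\phi(\theta)}$ that goes once counterclockwise around the origin and satisfies $\phi'<0$ somewhere. Let $w(\theta)$ be a positive, periodic, real-analytic function. Define $R_0$ on $\sigma$ by $R_0\,dz/z=iw\,d\theta$. Then $R_0$ extends holomorphically near $\sigma$, and $\sigma$ is a non-singular leaf of $\Ree(R_0\,dz/z)$. Moreover,
\[
\Ree\,\frac1{2\pi i}\int_\sigma R_0^2\,\frac{dz}z=\frac1{2\pi}\int_0^{2\pi}\frac{w^2\,\phi'}{(r')^2+(\phi')^2}\,d\theta .
\]
Choose $w$ concentrated where $\phi'<0$, so that this number is negative.

By Runge's theorem, we can approximate $R_0$ near $\sigma$ by a Laurent polynomial $R$. Since $\int_\sigma R_0\,dz/z$ is imaginary, we may take the constant term of $R$ to be real. If the approximation is close enough, then $R\,dz/z$ has a neck, and the constant term $c$ of $R^2$ has negative real part.

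Suppose that $R$ involves only the powers $z^l$ with $|l|\leq D$. Put $\zeta=e^{2\pi i/(2D+1)}$ and $R^*(z)=\overline{R(\bar z)}$. The polynomials $R(\zeta^jz)$ and $R^*(\zeta^jz)$, for $0\leq j\leq2D$, all give forms with necks. The sum of their squares is the negative constant $2(2D+1)\Ree c$.
\end{proof}

\subsection{A non-degenerate critical point}

\begin{prop}\label{prop:model}
There is $g_0$ such that every surface $S$ of genus $g\geq g_0$ has a non-separating simple closed curve $\beta$, a point $X_0\in\T(S)$ and holomorphic $1$-forms $\omega_1,\dots,\omega_k$ on $X_0$ with the following properties. Each $\omega_i$ has a neck at $\beta$, and $X_0$ is a non-degenerate critical point of
\[
H(X)=\sum_{i=1}^k\big\|[\Ree\omega_i]\big\|_X^2 .
\]
\end{prop}

\begin{proof}
\emph{The surface.} Let $D\geq1$ bound the exponents of the polynomials in Lemma \ref{lm:laurent}. Let $A=\{1/\varrho\leq|z|\leq\varrho\}$ be an annulus that contains closed leaves of all the forms $R_j\,dz/z$ in its interior. For integers $a,b>6D$ and small $s>0$, let $X_0$ be the compact Riemann surface defined by
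\[
y^3=\big(1-(sz)^a\big)\big(1-(s/z)^b\big).
\]
Its genus is $a^++b^+-2$, where $a^+=a$ if $3\mid a$ and $a^+=a+1$ otherwise, and similarly for $b^+$. Every sufficiently large integer occurs. A curve with maps of degrees $2$ and $3$ to $\mathbb P^1$ has genus at most $2$, so $X_0$ is not hyperelliptic. The forms $z^l\,dz/(zy)$ are holomorphic for $|l|<\min(a,b)/3$, hence for $|l|\leq2D$.

Over $A$ there is a branch of $y$ that tends uniformly to $1$ as $s\to0$. We identify $A$ with this sheet, and let $\beta$ be its unit circle. The preimages of $\{|z|<1\}$ and $\{|z|>1\}$ are connected and meet along three circles, so $\beta$ is non-separating.

Consider the linear equations
\[
\int_\beta z^l\omega_0=2\pi i\,\delta_{l0}\quad(|l|\leq D),\qquad\omega_0=Q(z)\frac{dz}{zy},
\]
where the unknown $Q$ is a Laurent polynomial with exponents in $[-D,D]$. For $s=0$ the system is invertible and its solution is $Q=1$. So it has a solution for small $s$, and $\omega_0\to dz/z$ uniformly on $A$. The forms $\omega_0$ and $R_j(z)\omega_0$ are holomorphic on $X_0$ and have imaginary periods on $\beta$. They therefore have necks at $\beta$ for small $s$. We fix such an $s$.

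\emph{The critical point.} By Ahlfors' variational formula, the differential of $\|[\Ree\omega]\|^2$ at $X_0$ is a universal multiple of the quadratic differential $\omega^2$. By Lemma \ref{lm:laurent}, $X_0$ is thus a critical point of
\[
H_0=t\,\|[\Ree\omega_0]\|^2+\sum_j\|[\Ree(R_j\omega_0)]\|^2 .
\]

\emph{Non-degeneracy.} Let $\psi_1,\dots,\psi_{g-1}$ be a basis of the space $W$ of holomorphic $1$-forms with zero period on $\beta$. Put
\[
H_W=\sum_l\big(\|[\Ree\psi_l]\|^2+\|[\Imm\psi_l]\|^2\big).
\]
For a complex cohomology class, the difference of the squared norms of its $(1,0)$ and $(0,1)$ parts is independent of $X$. Hence $H_W$ is a constant plus $2\sum_l\|[\psi_l]^{0,1}\|^2$, and it has a minimum at $X_0$.

We claim that the Hessian of $H_W$ is positive definite. The derivative of $[\psi]^{0,1}$ along $\nu\in H^1(X_0,K^{-1})$ is, up to a constant, the cup product $\nu\cdot\psi$. So if $\nu$ is in the kernel of the Hessian, then $W$ lies in the kernel of the symmetric bilinear form $(\omega,\omega')\mapsto\langle\nu,\omega\omega'\rangle$ on $H^0(X_0,K)$. This form is then $\kappa\int_\beta\omega\int_\beta\omega'$ for some $\kappa\in\C$. The identity $(z\omega_0)(z^{-1}\omega_0)=\omega_0^2$ gives $0=\kappa(2\pi i)^2$, so $\kappa=0$. By Noether's theorem (\cite[III.2]{ACGH}), products of holomorphic $1$-forms span $H^0(X_0,K^2)$. Thus $\nu=0$, which proves the claim.

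For small $u>0$, let $\omega_1,\dots,\omega_k$ be the forms $R_j\omega_0$ together with the $4(g-1)$ forms
\[
\sqrt{\tfrac{t}{4(g-1)}}\;\big(\omega_0+i^ru\,\psi_l\big),\qquad0\leq r\leq3,\quad1\leq l\leq g-1 .
\]
They all have necks at $\beta$, and $H=H_0+\frac{tu^2}{2(g-1)}H_W$. The determinant of the Hessian of $H$ at $X_0$ is a non-zero polynomial in $u^2$. It is therefore non-zero for a suitable small $u$.
\end{proof}

\section{Minimal surfaces and the Hitchin component}\label{sec:hitchin}

Let $Y=\SL(n,\R)/\SO(n)$, with base point $o$. For $g\in\SL(n,\R)$, let $\vec d(g)$ and $\vec\ell(g)$ be the non-increasing lists of logarithms of the singular values and of the moduli of the eigenvalues of $g$. We normalize the metric by $d(o,go)=\|\vec d(g)\|$, so that a tangent vector is a symmetric matrix $A$ with $|A|^2=\tr A^2$. The vector $\vec d(gh)$ is majorized by $\vec d(g)+\vec d(h)$. In particular,
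\begin{equation}\label{eq:major}
\|\vec d(g_1\cdots g_s)\|\leq\|\vec d(g_1)+\dots+\vec d(g_s)\| .
\end{equation}

A representation is \emph{Fuchsian} if it is the composition of a discrete faithful representation into $\SL(2,\R)$ with the irreducible representation of dimension $n$. It is \emph{Hitchin} if it can be joined to a Fuchsian one by a path. A Hitchin representation $\rho$ has an equivariant limit curve $\xi=(\xi^1\subset\dots\subset\xi^{n-1})$ from $\partial\Gamma$ to the space of full flags. Distinct points give transverse flags, and the attracting point of $\gamma$ is sent to the attracting flag of $\rho(\gamma)$ (\cite{Lab06}).

Fix $r$. For points $p\in\partial\Gamma$, choose non-zero vectors $v_p^r\in\Lambda^r\xi^r(p)$ and $v_p^{n-r}\in\Lambda^{n-r}\xi^{n-r}(p)$, and put $[p,q]=|v^r_p\wedge v_q^{n-r}|$. By \cite[Section 3]{MZ}, we have $[p_1,p_3][p_2,p_4]\geq[p_1,p_4][p_2,p_3]$ for cyclically ordered points, and the same holds with $r$ and $n-r$ exchanged. So any positive multiple $\kappa(p,q)$ of $\log([p,q][q,p])$ is symmetric and satisfies
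\begin{equation}\label{eq:ptolemy}
\begin{split}
\kappa(p_1,p_3)+\kappa(p_2,p_4)\geq\max\big\{&\kappa(p_1,p_2)+\kappa(p_3,p_4),\\
&\kappa(p_1,p_4)+\kappa(p_2,p_3)\big\}.
\end{split}
\end{equation}

The energy of $\rho$ is $E_\rho(X)=\inf\int_X|df|^2$, taken over $\rho$-equivariant maps $f:\widetilde X\to Y$. For Hitchin $\rho$ the infimum is attained by a unique harmonic map (\cite{Cor}), and it is smooth in $(\rho,X)$ (\cite{Sle}). The critical points of $E_\rho$ are the points where this map is conformal (\cite{Lab08}). These maps are the equivariant minimal surfaces of $\rho$. Like extremal length, $E_\rho$ changes by a factor of at most $K$ under a $K$-quasiconformal deformation.

\subsection{Some estimates}

\begin{lemma}\label{lm:persist}
Let $H$ be a smooth function with a non-degenerate critical point at $X_0$. There are $\theta,\varrho_0>0$ with the following property. Let $0<\varrho\leq\varrho_0$, and let $E$ be a positive multiple of the energy of a Hitchin representation. If $|E-H|\leq\theta\varrho^2$ on $\{|x|\leq2\varrho\}$, then $E$ has a critical point in $\{|x|<\varrho\}$.
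\end{lemma}

\begin{proof}
The energy of a fixed map is a smooth function of $x$. Its second derivatives are bounded by a constant times its value, and the constant does not depend on the map or the target. Applying this to the harmonic map at $x$ gives
\[
E(x+y)\leq E(x)+dE_x(y)+CE(x)|y|^2 .
\]
Put $G=E-H$ and assume $\theta\leq1$. For $|x|,|y|\leq\varrho$ we get $-2\theta\varrho^2\leq dG_x(y)+C'|y|^2$, where $C'$ depends only on $H$ and the chart. Taking $y$ of length $\sqrt\theta\varrho$ in the direction of $-\nabla G$ gives $|\nabla G|\leq(2+C')\sqrt\theta\varrho$. On the sphere $|x|=\varrho$ we have $|\nabla H|\geq c\varrho$ for a fixed $c>0$. So for small $\theta$ the field $\nabla E$ has the same degree $\pm1$ on this sphere as $\nabla H$, and it vanishes inside.
\end{proof}

\begin{lemma}\label{lm:grid}
Suppose that $X$ is tiled by Euclidean squares, and let $F$ be a $\rho$-equivariant map from the lifted vertices to $Y$. Then $E_\rho(X)\leq\sum d(F(z),F(z'))^2$, where the sum is over the edges $zz'$ of the tiling of $X$.
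\end{lemma}

\begin{proof}
Map the edges to geodesics. Fill each square with the geodesics that join corresponding points of two opposite sides. By convexity of the distance, the energy of a square is at most half the sum of the squared lengths of the images of its four sides.
\end{proof}

Given an integer $L\geq2$, assume $n\geq2L^k$. For $1\leq i\leq k$, set
\[
\eps=L^{-1/2},\qquad r_i=L^i,\qquad\eta_i=(2r_i)^{-1/2},\qquad
P_i=\eta_i(\underbrace{1,\dots,1}_{r_i},0,\dots,0,\underbrace{-1,\dots,-1}_{r_i}),
\]
and put $\eta_{k+1}=0$. We identify vectors with diagonal matrices. Then
\begin{equation}\label{eq:orth}
\|P_i\|=1,\qquad0\leq\langle P_i,P_j\rangle\leq\eps\quad(i\neq j),\qquad\sqrt{r_i}\,\eta_{i+1}\leq\eps .
\end{equation}
For a symmetric matrix $A$, let $N_i(A)$ be the maximum of $\tr(AQ)$ over the orthogonal conjugates $Q$ of $P_i$. This defines an invariant Finsler metric on $Y$. The $N_i$-length of any path from a point $y$ to $gy$ is at least $\langle P_i,\vec\ell(g)\rangle$.

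\begin{lemma}\label{lm:bessel}
Let $A$ be a linear map from $\R^2$ to the symmetric matrices, and let $e_1,\dots,e_k$ be unit vectors. Then $\sum_iN_i(Ae_i)^2\leq(1+k\eps)|A|^2$.
\end{lemma}

\begin{proof}
Write $N_i(Ae_i)=\langle A,Q_i\otimes e_i\rangle$, with $Q_i$ conjugate to $P_i$. For $i<j$, the trace norm of $Q_i$ is $2r_i\eta_i$ and the operator norm of $Q_j$ is $\eta_j$. So $|\tr(Q_iQ_j)|\leq\eps$. The Gram matrix of the unit vectors $Q_i\otimes e_i$ therefore has norm at most $1+k\eps$.
\end{proof}

\begin{lemma}\label{lm:rank}
Suppose that $g\in\SL(n,\R)$ is the identity on a subspace of codimension at most $2r$, and that $Q^{\pm1}$ have operator norm at most $e^M$. Then $\|\vec d(QgQ^{-1})-\vec d(g)\|\leq4M\sqrt r$.
\end{lemma}

\begin{proof}
Corresponding entries of the two vectors differ by at most $2M$. By the min-max principle, both vectors vanish outside their first $2r$ and last $2r$ entries.
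\end{proof}

\section{Degeneration of the energy}\label{sec:degeneration}

We now prove Theorem \ref{thmC}. The representations are obtained by shearing a Fuchsian one along a maximal lamination, with $\mu_i$ governing the shear in the direction $P_i$. This is a special case of the deformations in \cite{BD} and \cite{FG}, which we write in a form modeled on \cite{Pen}. We bound the energy from above with a test map, and from below with \eqref{eq:ptolemy}.

By (E1) and density, we may assume that each $\mu_i$ is a weighted multicurve that contains $\beta$ with positive weight.

\subsection{Laminations and trees}
Fix an auxiliary hyperbolic metric and realize all curves as geodesics. Take an ideal triangulation of $S\setminus\beta$ and spin it around $\beta$, turning left on both sides. This gives a maximal lamination $\Ll$ whose only closed leaf is $\beta$. From now on, \emph{leaf} and \emph{triangle} refer to the lift of $\Ll$ to $\widetilde S$.

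Every leaf has its endpoints in the set $\Pp\subset\partial\Gamma$ of endpoints of lifts of $\beta$. The leaves ending at $p\in\Pp$ are a lift $pp^*$ of $\beta$ and a \emph{fan} $(pq_j)_{j\in\Z}$ on one side of it. Consecutive leaves of the fan bound a triangle, and $q_j\to p^*$ as $j\to+\infty$. The fan at $p^*$ lies on the other side of $pp^*$.

Let $T_i$ be the tree dual to $\mu_i$. Let $o_i(p)\in T_i$ be the vertex dual to the complementary region of $\widetilde\mu_i$ that is adjacent to $pp^*$ on the side of the fan at $p$. Write $d_i(p,q)$ for the distance from $o_i(p)$ to $o_i(q)$.

A leaf $e=pq$ determines the segment $[o_i(p),o_i(q)]$, of length $w_i(e)=d_i(p,q)$. In a triangle $pqq'$, the segments of $pq$ and $pq'$ share an initial subsegment. Its length $c_i$ is the \emph{corner weight} at $p$. Each $w_i(e)$ is the sum of the corner weights at the two ends of $e$, in either triangle adjacent to $e$.

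Only finitely many lifts of curves of $\mu_i$ cross $pq_0$. None of them meets $pp^*$ or shares an endpoint with it, so none crosses $pq_j$ for large $j$. Hence
\begin{equation}\label{eq:fan}
\begin{aligned}
d_i(q_0,q_j)&=d_i(q_0,p)+d_i(p,q_j)\quad\text{for all large }j,\\
d_i(q_0,p^*)&=d_i(q_0,p)+d_i(p,p^*).
\end{aligned}
\end{equation}

A \emph{state} is a pair $\sa=(e,p)$, where $e$ is a leaf and $p$ is an endpoint of $e$. A \emph{marking} for $T_i$ is a triple $(e,p,s)$ with $0\leq s\leq w_i(e)$. It represents the point of the segment of $e$ at distance $s$ from $o_i(p)$. If $e=pq$, we identify $(e,p,s)$ with $(e,q,w_i(e)-s)$. We allow two kinds of moves.
\begin{itemize}
\item A \emph{slide} changes $s$ to $s'$. Its length is $|s-s'|$.
\item A \emph{switch} changes $(e,p,s)$ to $(e',p,s)$. Either $e$ and $e'$ bound a corner at $p$ and $s\leq c_i$, or $s=0$ and $e,e'$ are any two leaves ending at $p$.
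\end{itemize}

\begin{lemma}\label{lm:moves}
Every point of $T_i$ is represented by a marking. Any two markings are joined by finitely many moves, with slides of total length equal to the distance between the points that they represent.
\end{lemma}

\begin{proof}
A point $t\in T_i$ corresponds to a convex set $\Omega_t\subset\widetilde S$, which is either a lifted curve or a closed complementary region. The point $t$ lies in the segment of $e$ exactly when $e$ meets $\Omega_t$. Since $\Ll$ is maximal, every edge of $T_i$ lies in the segment of some leaf. So every point is represented, and a geodesic of $T_i$ is a concatenation of finitely many slides.

It remains to join two markings of the same point $t$ by switches. Connect their leaves by a geodesic arc in $\Omega_t$. Every leaf that meets this arc has $t$ in its segment. The arc crosses finitely many tails of fans, and finitely many triangles outside these tails. Each of these triangles gives a switch at a corner. If the arc crosses the tail of the fan at $p$, then $t=o_i(p)$ by \eqref{eq:fan}, and one switch with $s=0$ passes through the whole tail.
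\end{proof}

\subsection{A path of representations}\label{subsec:path}
Let $\rho_0$ be any Fuchsian representation, with limit curve $\xi_0$. For a state $\sa=(pq,p)$, the lines $\xi_0^j(p)\cap\xi_0^{n+1-j}(q)$ decompose $\R^n$. For $v\in\R^n$, let $v^{\sa}$ be the endomorphism that acts by $v_j$ on the $j$-th line. If $v$ is a linear combination of the $P_i$, then $v^{(pq,q)}=-v^{(pq,p)}$.

For $m\geq0$ and $1\leq i\leq k+1$, attach to each leaf and to each corner the vectors
\[
W_i(e)=m\sum_{j\geq i}w_j(e)P_j,\qquad V_i=m\sum_{j\geq i}c_jP_j .
\]
Their entries are non-increasing. We define matrices $C_i(\sa,\sbb)$ by three rules.
\begin{enumerate}[(1)]
\item If $\sa$ and $\sbb$ are the two states of one leaf $e$, then $C_i(\sa,\sbb)=\exp(-W_i(e)^{\sa})$.
\item If $\sa=(e,p)$ and $\sbb=(e',p)$ bound a corner, then $C_i(\sa,\sbb)=\exp(-V_i^{\sa})\exp(V_i^{\sbb})$.
\item If $\sa=(pq_0,p)$ and $\sbb=(pp^*,p)$, then $C_i(\sa,\sbb)$ is the infinite product of the matrices (2) along the fan.
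\end{enumerate}

To see that (3) converges, let $u$ be the unipotent matrix that preserves $\xi_0(p)$ and takes the decomposition of $\sa$ to that of $\sbb$ in (2). For any non-increasing vector $v$,
\begin{equation}\label{eq:unip}
\exp(-v^{\sa})\exp(v^{\sbb})=\big(\exp(-v^{\sa})\,u\,\exp(v^{\sa})\big)\,u^{-1}.
\end{equation}
In a basis adapted to $\sa$, the matrix $u$ is upper triangular, and this conjugation does not increase the size of any of its entries. Along a fan, the adapted bases can be chosen to converge, and $u$ tends to the identity geometrically. So (3) converges uniformly in $m$.

Around a triangle, the six matrices of types (1) and (2) have the form $g_{\sa}^{-1}g_{\sbb}$, where $g_{\sa}=\exp(V_i^{\sa})$ is formed with the corner at $\sa$. Their product is therefore the identity. The triangles are glued in the pattern of a tree in each component of the preimage of $S\setminus\beta$, and so are these components along the lifts of $\beta$. Thus $C_i$ extends uniquely to all pairs of states, with
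\[
C_i(\sa,\sbb)C_i(\sbb,\mathsf c)=C_i(\sa,\mathsf c),\qquad C_i(\gamma\sa,\gamma\sbb)=\rho_0(\gamma)C_i(\sa,\sbb)\rho_0(\gamma)^{-1}.
\]

\smallskip\noindent\emph{Conventions.} We write $O(1)$ for a quantity that stays bounded as $m\to\infty$, all other data being fixed. The letter $K$ denotes constants that depend only on the multicurves, on $\Ll$, and on finitely many chosen states, markings or curves. In particular, $K$ does not depend on $L$, $n$, $m$ or $\rho_0$.

\smallskip
The construction has the following properties.
\begin{enumerate}[(C1)]
\item If $\sa$ and $\sbb$ have the same endpoint $p$, then $C_i(\sa,\sbb)^{\pm1}$ is $O(1)$, is unipotent, and preserves $\xi_0(p)$. For $i\leq k$, the matrices $C_i(\sa,\sbb)$ and $C_{i+1}(\sa,\sbb)$ induce the same map on $\xi_0^{n-r_i}(p)/\xi_0^{r_i}(p)$.
\item For any two fixed states, $\log\|C_i(\sa,\sbb)^{\pm1}\|\leq Km\eta_i+O(1)$.
\end{enumerate}
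The last assertion of (C1) holds because $P_i^{\sa}$ acts as zero on this subquotient for every state $\sa$ at $p$. For (C2), write $C_i(\sa,\sbb)$ as a finite product of matrices of types (1), (2) and (3).

Fix a state $\sa_0$ and define representations
\[
\rho^{(i)}(\gamma)=C_i(\sa_0,\gamma\sa_0)\rho_0(\gamma),\qquad\rho_m=\rho^{(1)}.
\]
Then $\rho^{(k+1)}=\rho_0$. The path $\rho_m$ is continuous and starts at $\rho_0$, so it consists of Hitchin representations.

If $\gamma$ fixes $p\in\Pp$, then it fixes the state $\sa=(pp^*,p)$. Hence $\rho_m(\gamma)$ is the conjugate of $\rho_0(\gamma)$ by $C_1(\sa_0,\sa)$. So the conjugacy class of $\rho_m(\beta)$ is constant. Using (C1), we also see that the limit curve of $\rho_m$ satisfies
\begin{equation}\label{eq:flags}
\xi_m(p)=C_1(\sa_0,\sa)\,\xi_0(p)\quad\text{for every state $\sa$ at $p$}.
\end{equation}

\subsection{Convergence of the energy}
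Put $\Phi=\sum_i\Ext(\mu_i)$. We call $X$ \emph{square-tiled} if it carries a holomorphic $1$-form whose absolute and relative periods lie in $\Z+i\Z$. By period coordinates, such surfaces are dense in $\T(S)$.

\begin{prop}\label{prop:energy}
Let $X$ be square-tiled and let $\delta>0$. There is a constant $K$, independent of $L$, $n$ and $\rho_0$, such that
\[
\limsup_{m\to\infty}\big|m^{-2}E_{\rho_m}(X)-\Phi(X)\big|\leq\delta+K\eps .
\]
\end{prop}

\begin{proof}
\emph{Part I: the upper bound.} For a marking $\mathbf t=(e,p,s)$ for $T_i$, put $\sa=(e,p)$ and
\[
A_i(\mathbf t)=C_i(\sa_0,\sa)\exp(-msP_i^{\sa})\,C_{i+1}(\sa_0,\sa)^{-1}.
\]
By rule (1), this does not depend on which endpoint of $e$ is used. It satisfies
\begin{equation}\label{eq:equiv}
A_i(\gamma\mathbf t)=\rho^{(i)}(\gamma)A_i(\mathbf t)\rho^{(i+1)}(\gamma)^{-1}.
\end{equation}
By (C2), $\log\|A_i(\mathbf t)^{\pm1}\|\leq Km\eta_i+O(1)$.

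Suppose that $\mathbf t'$ is obtained from $\mathbf t$ by one move. Then
\begin{equation}\label{eq:move}
A_i(\mathbf t)^{-1}A_i(\mathbf t')=C_{i+1}(\sa_0,\sa)\,Z\,C_{i+1}(\sa_0,\sa)^{-1}.
\end{equation}
For a slide, $Z=\exp(m(s-s')P_i^{\sa})$. For a switch to the state $\sbb$,
\[
Z=\big(\exp(msP_i^{\sa})\,C_i(\sa,\sbb)\exp(-msP_i^{\sbb})\big)\,C_{i+1}(\sa,\sbb)^{-1}.
\]
In the second case $Z^{\pm1}=O(1)$. This is (C1) if $s=0$. Otherwise, the expression in parentheses is \eqref{eq:unip} with $v=V_i-msP_i$, which is non-increasing because $s\leq c_i$.

In both cases, $Z$ preserves $\xi_0(p)$ and acts trivially on $\xi_0^{n-r_i}(p)/\xi_0^{r_i}(p)$. It is therefore the identity on a subspace of codimension at most $2r_i$. Now let $D$ be a conjugate of \eqref{eq:move} by a matrix $Q$ with $\log\|Q^{\pm1}\|\leq Km\eta_{i+1}+O(1)$. Lemma \ref{lm:rank}, (C2) and \eqref{eq:orth} give
\begin{equation}\label{eq:onemove}
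\big\|\vec d(D)-m\,l\,P_i\big\|\leq Km\eps+O(1),
\end{equation}
where $l$ is the length of the move, and $l=0$ for a switch.

Let $f_i:\widetilde X\to T_i$ be the minimizers in (E3). Collapsing small discs about the zeros of the tiling form changes their energies arbitrarily little. After doing so, the $f_i$ are Lipschitz for the flat metric and piecewise smooth. Riemann sums then converge to their energies, so on a fine enough subdivision of the tiling we have
\begin{equation}\label{eq:riemann}
\sum_{zz'}\sum_i d_{T_i}\big(f_i(z),f_i(z')\big)^2\leq\Phi(X)+\delta .
\end{equation}
For each lifted vertex $z$, choose a marking $\mathbf t_i(z)$ of $f_i(z)$, equivariantly. Choose also a $\rho_0$-equivariant map $y$ from the lifted vertices to $Y$. By \eqref{eq:equiv}, the map
\[
F(z)=A_1(\mathbf t_1(z))\cdots A_k(\mathbf t_k(z))\,y(z)
\]
is $\rho_m$-equivariant.

Fix one lift $zz'$ of each of the finitely many edges. Write $A_i$ and $A_i'$ for the factors at $z$ and $z'$, and put $Q_i=A_{i+1}\cdots A_k$. Then
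\[
(A_1\cdots A_k)^{-1}(A_1'\cdots A_k')=\prod_{i=1}^kQ_i^{-1}\big(A_i^{-1}A_i'\big)Q_i ,
\]
and $\log\|Q_i^{\pm1}\|\leq Km\eta_{i+1}+O(1)$. Decompose each $A_i^{-1}A_i'$ into moves, as in Lemma \ref{lm:moves}. By \eqref{eq:major} and \eqref{eq:onemove},
\[
d(F(z),F(z'))\leq m\,\Big\|\sum_id_{T_i}\big(f_i(z),f_i(z')\big)P_i\Big\|+Km\eps+O(1).
\]
Together with \eqref{eq:orth}, \eqref{eq:riemann} and Lemma \ref{lm:grid}, this gives
\[
\limsup_{m\to\infty}m^{-2}E_{\rho_m}(X)\leq\Phi(X)+\delta+K\eps .
\]

\smallskip
\emph{Part II: the lower bound.} Fix $i$, and write $d=d_i$ and $r=r_i$. For functions of $m$, let $f\succeq f'$ mean $f\geq f'-Km\eps-O(1)$. We first show that, for every $\gamma\in\Gamma$,
\begin{equation}\label{eq:length}
\langle P_i,\vec\ell(\rho_m(\gamma))\rangle\succeq m\,i(\mu_i,\gamma).
\end{equation}

For $p\in\Pp$, choose vectors $v_p^r$ and $v_p^{n-r}$ for $\rho_0$, and transport them by $C_1(\sa_0,\sa)$, where $\sa$ is a state at $p$. By (C1) and \eqref{eq:flags}, the results do not depend on $\sa$ and are vectors for $\rho_m$. At the other points of $\partial\Gamma$, make any choice. Let $\kappa(p,q)=\eta_i\log([p,q][q,p])$ be the resulting function for $\rho_m$.

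If $e=pq$ is a leaf, rule (1) gives $\kappa(p,q)=\langle P_i,W_1(e)\rangle+O(1)$. By \eqref{eq:orth},
\begin{equation}\label{eq:leaf}
|\kappa(p,q)-m\,d(p,q)|\leq Km\eps+O(1).
\end{equation}
Call a pair $p,q\in\Pp$ \emph{good} if $\kappa(p,q)\succeq m\,d(p,q)$. The endpoints of any leaf form a good pair.

Let $b$ be the distance from a point of $T_i$, or a Busemann function on $T_i$, and write $b(p)=b(o_i(p))$. Fix $x\in\partial\Gamma$ and put $U(p)=\kappa(x,p)-m\,b(p)$. Suppose that $x,p,q,p'$ are cyclically ordered, that $pp'$ is a leaf, and that the pairs $p,q$ and $q,p'$ are good. We claim that
\begin{equation}\label{eq:step}
U(q)\succeq\min\{U(p),U(p')\}.
\end{equation}
Indeed, the four-point condition in a tree gives
\[
b(q)+d(p,p')\leq\max\{b(p)+d(q,p'),\ b(p')+d(p,q)\}.
\]
Say that the first term is the larger one. By \eqref{eq:ptolemy}, we have $\kappa(x,q)+\kappa(p,p')\geq\kappa(x,p)+\kappa(q,p')$. Subtracting $m$ times the previous inequality and using \eqref{eq:leaf} gives $U(q)\succeq U(p)$. The other case is symmetric.

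Next, for every leaf $pq_0$ of a fan, the pair $q_0,p^*$ is good. To see this, take $x=q_0$ and $b=d(q_0,\cdot)$. Then $U(p)\succeq0$ and $U(q_1)\succeq0$. Applying \eqref{eq:step} to successive triangles of the fan shows that the pair $q_0,q_j$ is good for each fixed $j\geq1$. Choose $j$ as in \eqref{eq:fan}. Then \eqref{eq:ptolemy}, applied to $p,q_0,q_j,p^*$, gives
\[
\kappa(q_0,p^*)\geq\kappa(q_0,q_j)+\kappa(p,p^*)-\kappa(p,q_j)\succeq m\,d(q_0,p^*).
\]

To prove \eqref{eq:length}, we may assume $i(\mu_i,\gamma)>0$. Let $x$ be the repelling point of $\gamma$, which does not lie in $\Pp$. Let $b$ be a Busemann function at the repelling end of $\gamma$ in $T_i$. Choose a leaf $e$ crossed by the axis of $\gamma$. Between $e$ and $\gamma e$, the axis crosses finitely many tails of fans and finitely many other triangles. Replace the tail from $pq_0$ to $pp^*$ by the single triangle $pq_0p^*$, whose third side is a good pair. We can then go from $e$ to $\gamma e$ by finitely many applications of \eqref{eq:step}. Thus
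\[
\min_{p\in\partial e}U(\gamma p)\succeq\min_{p\in\partial e}U(p).
\]
On the other hand, $b(\gamma p)=b(p)+i(\mu_i,\gamma)$. The vectors chosen at $\gamma p$ are the images under $\rho_m(\gamma)$ of those chosen at $p$, up to factors independent of $m$. Since $\xi_m(x)$ is the repelling flag of $\rho_m(\gamma)$, we get
\[
\kappa(x,\gamma p)=\kappa(x,p)+\langle P_i,\vec\ell(\rho_m(\gamma))\rangle+O(1).
\]
This proves \eqref{eq:length}.

By (E2), there are weighted multicurves $\nu_i=\sum_\gamma h_{i\gamma}\gamma$ with
\[
\frac{i(\mu_i,\nu_i)^2}{\Ext_X(\nu_i)}\geq\Ext_X(\mu_i)-\frac{\delta}{k}.
\]
The flat metric associated with $\nu_i$ has area $\Ext_X(\nu_i)$. Let $e_i$ be a unit vector along its closed vertical leaves, and let $f$ be any $\rho_m$-equivariant map. Integrating over the cylinders and applying the Cauchy--Schwarz inequality gives
\[
\int_XN_i(df(e_i))^2\,dA\geq\frac1{\Ext_X(\nu_i)}\Big(\sum_\gamma h_{i\gamma}\langle P_i,\vec\ell(\rho_m(\gamma))\rangle\Big)^2 .
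\]
The left side is conformally invariant, so we may compute all $k$ integrals in one metric. Summing over $i$, and using Lemma \ref{lm:bessel} and \eqref{eq:length} for the finitely many curves involved, we obtain
\[
\liminf_{m\to\infty}m^{-2}E_{\rho_m}(X)\geq\Phi(X)-\delta-K\eps.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
The functions $\log E_\rho$ and $\log\Phi$ are $2$-Lipschitz for the Teichm\"uller distance. So it is enough to control $m^{-2}E_{\rho_m}-\Phi$ on a sufficiently dense finite set of square-tiled surfaces near $\mathcal K$. By Proposition \ref{prop:energy}, there is an $L$ such that, for every $n\geq2L^k$ and every Fuchsian $\rho_0$,
\begin{equation}\label{eq:uniform}
\limsup_{m\to\infty}\ \sup_{\mathcal K}\big|m^{-2}E_{\rho_m}-\Phi\big|\leq\delta .
\end{equation}

The twist $\tau$ preserves $\Ll$ and each $\mu_i$. Therefore $\rho_m\circ\tau^j$ is conjugate to the path built in Section \ref{subsec:path} from the Fuchsian representation $\rho_0\circ\tau^j$, and \eqref{eq:uniform} holds for it too. Finally, $E_{\rho_m}(\tau^jX)=E_{\rho_m\circ\tau^j}(X)$ and $\Phi(\tau^jX)=\Phi(X)$.
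\end{proof}

\section{Minimal surfaces with a neck}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thmA}]
Take $\beta$, $X_0$, $\omega_i$ and $H$ from Proposition \ref{prop:model}. The foliations $\mu_i$ defined by $\Ree\omega_i$ satisfy $i(\mu_i,\beta)=0$. By Lemma \ref{lm:hodge}, $\Phi-H=o(|x|^2)$. Let $\theta$ and $\varrho_0$ be given by Lemma \ref{lm:persist}. Choose $\varrho\leq\varrho_0$ such that $|\Phi-H|\leq\theta\varrho^2/3$ on the ball $\mathcal K=\{|x|\leq2\varrho\}$.

Apply Theorem \ref{thmC} with $\delta=\theta\varrho^2/3$. This determines $n_0$ and, for each $n\geq n_0$, a path $\rho_m$. None of these choices involves $N$.

The mapping class group acts properly on $\T(S)$. So there are integers $j_1,\dots,j_N$ such that the sets $\tau^{j_l}\mathcal K$ are pairwise at distance at least $N$. For large $m$, the representation $\rho=\rho_m$ satisfies
\[
\sup_{X\in\mathcal K}\big|m^{-2}E_\rho(\tau^{j_l}X)-H(X)\big|<\theta\varrho^2\qquad(1\leq l\leq N).
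\]
For fixed $m$, this is an open condition on $\rho$. Whenever it holds, Lemma \ref{lm:persist} applies to each $\rho\circ\tau^{j_l}$. It gives a critical point of $E_\rho$ in each of the sets $\tau^{j_l}\mathcal K$.
\end{proof}

\subsection{Comparison with the induced metric}
For $n=3$, induced lengths and translation lengths are uniformly comparable. This is what connects the mixed structures of \cite{OT} to the boundary points of Parreau's compactification (\cite{Par}). Theorem \ref{thmB} says that no such comparison exists in large rank.

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $\rho_m$ be as in the previous proof. For large $m$, let $X_m\in\mathcal K$ be a critical point of $E_{\rho_m}$, and let $\Sigma_m$ be the corresponding minimal surface. Its energy is at least $cm^2$. Here and below, $c$ and $C$ are positive constants independent of $m$.

Let $\varphi_m$ be the Higgs field of the harmonic map. The induced metric is a constant multiple of $|\varphi_m|^2$. The differentials $q_{m,j}=\tr\varphi_m^j$, for $2\leq j\leq n$, are holomorphic and satisfy $|q_{m,j}|^{2/j}\leq C|\varphi_m|^2$. Conversely, Simpson's main estimate (see \cite[Section 2]{Moc}) gives
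\[
\sup|\varphi_m|\leq C\big(1+\max_j\sup|q_{m,j}|^{1/j}\big),
\]
where norms are taken in the hyperbolic metrics of the surfaces $X_m\in\mathcal K$. Hence $\sup|q_{m,j}|\geq cm^j$ for some $j$.

Holomorphic $j$-differentials of sup norm one on surfaces in $\mathcal K$ form a compact family, and each has finitely many zeros. The systoles of their flat metrics are therefore bounded below. It follows that every essential loop has induced length at least $cm$. The conjugacy class of $\rho_m(\beta)$ is constant by Theorem \ref{thmC}.
\end{proof}

After rescaling by $m$, the induced metrics thus keep a positive systole, while the translation length of $\beta$ tends to zero.

\subsection{Other groups and open questions}\label{sec:questions}
The matrices $P_i^{\sa}$ are skew for the bilinear form preserved by $\rho_0$. So $\rho_m$ takes values in $\mathrm{Sp}(2r,\R)$ if $n=2r$, and in $\SO(r,r+1)$ if $n=2r+1$. By uniqueness, the harmonic maps of Hitchin representations into these subgroups lie in the corresponding totally geodesic subspaces. Theorems \ref{thmA} and \ref{thmB} therefore also hold for the Hitchin components of these groups, for large $r$.

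We have not computed $g_0$ or $n_0$, and our method does not reach small ranks such as $n=4$. We make no claim about the stability of the surfaces that we construct. Finally, the representation in Theorem \ref{thmA} depends on $N$. We do not know whether a single Hitchin representation can have infinitely many equivariant minimal surfaces.

\end{document}
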